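\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\Zb}{{\mathbb Z}}
\newcommand{\Qb}{{\mathbb Q}}
\newcommand{\Rb}{{\mathbb R}}
\newcommand{\Fb}{{\mathbb F}}
\newcommand{\Kb}{{\mathbb K}}
\newcommand{\Bb}{{\mathbb B}}
\newcommand{\Pb}{{\mathbb P}}
\newcommand{\Eb}{{\mathbb E}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\ba}{{\mathbf a}}
\newcommand{\bb}{{\mathbf b}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\diam}{\operatorname{diam}}

\allowdisplaybreaks

\begin{document}

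\title[Finitary Bernoullicity of group automorphisms]{Finitary Bernoullicity of Ergodic Automorphisms of Compact Abelian Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every ergodic automorphism of a compact metrizable abelian group is finitarily isomorphic to a Bernoulli shift. Hence entropy, finite or infinite, classifies these automorphisms up to almost topological conjugacy.
\end{abstract}

\maketitle

\section{Introduction} \label{S-intro}

A continuous automorphism $T$ of a compact metrizable abelian group $X$ is both a homeomorphism and a transformation preserving the normalized Haar measure $\mu_X$. A \emph{finitary isomorphism} respects both structures: it is a measure isomorphism which restricts to a homeomorphism between invariant conull sets. The subject of this article is the classification of ergodic automorphisms up to finitary isomorphism.

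If the topology is ignored, every ergodic $T$ is isomorphic to a Bernoulli shift. This is due to Katznelson for tori \cite{Kat71}, and to Lind and Miles--Thomas in general \cite{Lind77, MT78}.

For hyperbolic toral automorphisms the isomorphism can be made finitary. Markov partitions \cite{AW70, Bowen70} lead to finite mixing Markov chains, and Keane and Smorodinsky showed that these are finitarily Bernoulli \cite{KS79a, KS79b}; see also \cite{AM79}.

Without expansiveness this route is closed. An irreducible nonexpansive ergodic automorphism of a compact connected abelian group has no nonzero homoclinic point and no Markov partition, finite or countable \cite{LS05}. In the toral case its fine smooth partitions are not even weak Bernoulli \cite{Lind82a}. Lind proved in 1982 that every ergodic automorphism of a compact abelian group is exponentially recurrent, which is necessary for being finitarily Bernoulli \cite{Lind82b}. Whether these automorphisms are finitarily Bernoulli was left open, and the survey of Miles, Staines and Ward records Lind's theorem as all that is known about the question \cite{MSW15}.

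General groups present difficulties that tori do not. Multiplication by $2$ on $\widehat{\Qb}$ is isometric in a $p$-adic direction for every odd prime $p$, and an arbitrary automorphism is an inverse limit of infinitely many extensions. The permanence results of Ornstein theory, which handle such limits in the measurable category, cannot be taken for granted: Gabor showed that a finitary factor of a Bernoulli shift need not be finitarily Bernoulli \cite{Gabor}.

Our starting point is an argument of Li and Liu \cite{LL21}. Building on \cite{LS22, Hayes21}, they showed that positively lopsided principal algebraic actions are almost topologically conjugate to Bernoulli shifts. They expand points in a set of digits of exactly the right size, so that independent digits produce the Haar measure. Two expansions of one point differ by a carry, and the probability of a carry is shown to be at most a fixed fraction of itself, hence zero. We follow the same two steps. In \cite{LL21} lopsidedness makes the carry die out. In our setting the carry moves isometrically, and we have to make it die out by permuting the digits.

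For $0<h<\infty$ let $\Bb_h$ be a Bernoulli shift of entropy $h$ on a finite alphabet. Let $\Bb_\infty$ be the shift on $[0,1]^\Zb$ with the product of Lebesgue measures.

\begin{theorem} \label{T-main}
Let $T$ be an ergodic automorphism of a nontrivial compact metrizable abelian group $X$, and let $h\in(0,\infty]$ be its entropy. Then $(X,\mu_X,T)$ is finitarily isomorphic to $\Bb_h$.
\end{theorem}

A finitary isomorphism is an \emph{almost topological conjugacy} if the two conull sets can be taken residual.

\begin{corollary} \label{C-almost}
Two ergodic automorphisms of compact metrizable abelian groups are almost topologically conjugate if and only if they have the same entropy.
\end{corollary}

\begin{corollary} \label{C-open}
An ergodic automorphism of a compact metrizable abelian group with finite entropy has an independent generator consisting, up to a null set, of finitely many disjoint open sets.
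\end{corollary}

The proof of Theorem~\ref{T-main} has two main ingredients. Put $R=\Zb[z^{\pm1}]$.

\begin{theorem} \label{T-field}
Let $\Kb$ be either a number field $\Qb(\alpha)$ with $\alpha$ neither $0$ nor a root of unity, or a field $\Fb_p(\alpha)$ with $\alpha$ transcendental. Let $z$ act on $\Kb$ as multiplication by $\alpha$. For every nonzero $R$-submodule $M$ of $\Kb$, the dual automorphism of $\widehat M$ is finitarily isomorphic to a Bernoulli shift on a finite alphabet.
\end{theorem}

The module $M$ need not be finitely generated. The second ingredient is a finitary form of Lind's splitting theorem \cite{Lind77, Lind78}. Specification is defined in Section~\ref{S-splitting}.

\begin{theorem} \label{T-split}
Let $Z$ be a closed invariant subgroup of $X$ with specification, and suppose that $Y=X/Z$ is nontrivial and ergodic. Then the quotient map has an equivariant section which is defined and continuous on a conull set. Consequently $X$ is finitarily isomorphic to $Y\times Z$ over $Y$.
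\end{theorem}

Several other ideas are borrowed. The set $P$ in Section~\ref{S-digit} is a nice set in the spirit of \cite{RL07}, and it is used as the base of a tower as in \cite{Young98}. Relabeling in order to synchronize is the idea of road coloring \cite{AGW77}, and the carry is recovered by coupling from the past \cite{PW96}. The proof of Theorem~\ref{T-split} follows Lind's use of specification. We do not treat nonabelian groups or actions of $\Zb^d$, and we obtain no bounds on coding lengths.

Section~\ref{S-prelim} collects facts about finitary isomorphisms and sets up coordinates. The digits are constructed in Section~\ref{S-digit}. Theorems~\ref{T-field} and \ref{T-split} are proved in Sections~\ref{S-Bernoulli} and \ref{S-splitting}, and Theorem~\ref{T-main} in Section~\ref{S-general}.

\section{Preliminaries} \label{S-prelim}

\subsection{Finitary isomorphisms}

A map is \emph{finitary} if its restriction to some conull set is continuous. We write $\cong$ for finitary isomorphism. This relation is transitive and passes to countable products. We use two published theorems.
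\begin{itemize}
\item[(KS)] Bernoulli shifts on finite alphabets with equal entropy are finitarily isomorphic \cite{KS79a}. In particular $\Bb_{h+h'}\cong\Bb_h\times\Bb_{h'}$.
\item[(R)] A stationary mixing Markov chain with countably many states, finite entropy and exponentially decaying return times is finitarily isomorphic to some $\Bb_h$ with $h<\infty$ \cite{Rudolph82}.
\end{itemize}
We apply (R) as follows. Let $p$ be a probability vector on a countable set whose elements $y$ have durations $|y|\in\{1,2,\dots\}$. The \emph{tower} over $p$ is the stationary chain on the pairs $(y,s)$, $0\le s<|y|$, which moves from $(y,s)$ to $(y,s+1)$, and from $(y,|y|-1)$ to $(y',0)$ with probability $p(y')$. It satisfies the hypotheses of (R) if the durations have greatest common divisor $1$ and exponential tails, and the number of elements of duration $\ell$ grows at most exponentially in $\ell$.

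\begin{lemma} \label{L-product}
For any finite or infinite sequence $h_n\in(0,\infty]$ with sum $h$, one has $\prod_n\Bb_{h_n}\cong\Bb_h$.
\end{lemma}
\begin{proof}
Binary expansion shows that $\Bb_\infty$ is finitarily isomorphic to an infinite product of copies of $\Bb_{\log2}$. So we may assume that all $h_n$ are finite and, by (KS), that the sequence is infinite. Two infinite series with the same sum have a common refinement in which each term is cut into finitely many parts. By (KS) the product therefore depends only on $h$. This settles the case $h=\infty$. For $h<\infty$ it remains to write $\Bb_h$ as some infinite product.

We claim that for every $\varepsilon>0$ and every finite window of $B=\Bb_h$ there is a splitting $B\cong\Bb_{h'}\times\Bb_{h''}$ such that, with probability at least $1-\varepsilon$, finitely many symbols of $\Bb_{h'}$ determine that window. Given the claim, split $B\cong B_1\times B_1'$, then $B_1'\cong B_2\times B_2'$, and so on. At step $n$ we can arrange that finite windows of $B_1,\dots,B_n$ determine the symbol of $B$ at time $0$ with probability at least $1-2^{-n}$. Then $B\cong\prod_nB_n$.

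To prove the claim, use (KS) to assume that $B=W\times W'$, where $W$ has alphabet $\{0,1\}$ and $W'$ has entropy $h_1>0$. It suffices to treat the symbol at time $0$. Cut $\Zb$ into intervals at the occurrences of $10^k$ in $W$. An interval has length $\ell>k$; call its first $\lceil\ell/k\rceil$ positions its slot. For each $\ell$, the slot contents of $W'$ in the successive intervals of length $\ell$ form an independent sequence of entropy at least $\ell h_1/k$. Put $h''=h_1/(2k)$. By (KS) we may recode this sequence as two independent sequences, one of $\Bb_{h''}$-words of length $\ell$ and one of remainders, the latter on an alphabet of size at most exponential in $\ell$. The words concatenate to a copy of $\Bb_{h''}$. It is independent of the process formed by $W$, the symbols outside the slots, and the remainders. That process is a tower to which (R) applies. It determines the symbol at time $0$ unless $0$ lies in a slot, which has probability at most $2/k$.
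\end{proof}

\subsection{Modules}

A general reference is \cite{Schmidt95}. The dual group $M$ of $X$ is a countable $R$-module, with $z$ acting as the dual of $T$. The automorphism is ergodic exactly when every $z^k-1$, $k\ge1$, acts injectively on $M$. We call a module \emph{basic} if it is isomorphic to a nonzero submodule of $\Qb(z)$ or of a field $\Kb$ as in Theorem~\ref{T-field}.

\begin{lemma} \label{L-chain}
If $T$ is ergodic and $M\ne0$, then $M$ is the union of a finite or infinite chain $0=M_0\subset M_1\subset\cdots$ with basic quotients $M_{n+1}/M_n$.
\end{lemma}
\begin{proof}
Let $R'$ be obtained from $R$ by inverting all $z^k-1$. Then $M$ embeds in the countable module $M'=R'\otimes_RM$. Since $R'$ is Noetherian, $M'$ is the union of a chain $(M_n')$ whose quotients have the form $R'/\mathfrak p$ with $\mathfrak p$ prime. The fraction field of $R'/\mathfrak p$ is generated by the image of $z$, which is neither $0$ nor a root of unity. So it is $\Qb(z)$ or a field $\Kb$. Take $M_n=M\cap M_n'$ and omit repetitions.
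\end{proof}

\subsection{Coordinates} \label{S-coord}

From here to the end of Section~\ref{S-Bernoulli}, $\Kb$, $\alpha$ and $M$ are as in Theorem~\ref{T-field}, and $X=\widehat M$. Dividing $M$ by one of its elements, we assume that it contains the ring $R_0$ generated by $\alpha^{\pm1}$.

Let $S$ be the finite set of places $v$ of $\Kb$ which are archimedean or satisfy $|\alpha|_v\ne1$. Put $V=\prod_{v\in S}\Kb_v$ and $\|x\|=\max_v|x_v|_v$, with the usual modulus at the archimedean places. The ring $R_0$ has finite index in the ring of $S$-integers, so it is discrete and cocompact in $V$ (see \cite[Section 7]{Schmidt95} for number fields). Identify $V$ with its dual by a pairing $\chi(xy)$, and put $\Lambda=R_0^\perp$. Then $\Lambda$ is a discrete cocompact $R_0$-submodule of $V$, and $X_0:=\widehat{R_0}=V/\Lambda$. Denote the quotient map by $\pi$.

Write $V=E\times F$, where $E$ collects the places with $|\alpha|_v>1$, and write $x=x^E+x^F$. Further $F=F_s\times F_c$, where $F_s$ collects the places with $|\alpha|_v<1$. Thus $F_c$ is a product of copies of $\mathbb C$, possibly trivial. By the product formula and Kronecker's theorem, $E$ and $F_s$ are nonzero. Fix $\theta<1$ which bounds $|\alpha|_v^{-1}$ on $E$ and $|\alpha|_v$ on $F_s$. Note that $\alpha$ does not increase distances in $F$, and that $\Lambda\cap E=0$, since $\alpha^{-t}n\to0$ for $n\in E$. We write $\vol$ for Haar measure on $E$ and on $F$; multiplication by $\alpha$ scales it on $E$ by some $\lambda>1$. Let $B_E(b)$ be the open ball of radius $b$ about $0$ in $E$, and $B(c,\delta)$ the closed ball of radius $\delta$ about $c$ in $F$.

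Let $H$ be the kernel of $X\to X_0$. Nonzero ideals of $R_0$ have finite index, so $M/R_0$ is a union of finite submodules. Hence there are open invariant subgroups $H=H_0\supseteq H_1\supseteq\cdots$ with trivial intersection. The formula $\tilde\pi(x)(y)=\chi(xy)$, $y\in M$, defines a continuous equivariant lift $\tilde\pi:V\to X$ of $\pi$. For $n\in\Lambda$ put $n^H=-\tilde\pi(n)\in H$. These elements are dense in $H$, because $\Lambda^\perp=R_0$.

\begin{example}
For $\alpha=2$ and $M=\Qb$ we have $E=\Rb$, $F=\Qb_2$ and $H\simeq\prod_{p\ne2}\Zb_p$. For $\alpha=(3+4i)/5$ both $E$ and $F_s$ are copies of $\Qb_5$, and $F_c=\mathbb C$.
\end{example}

\begin{lemma} \label{L-dense}
There are constants $\kappa$ and $K^{(j)}$, $j\ge0$, with the following property. For all $x\in V$, $h\in H$ and $0<\delta<1$ there is $n\in\Lambda$ with
$$\|(n-x)^F\|\le\delta,\qquad \|(n-x)^E\|\le K^{(j)}\delta^{-\kappa},\qquad n^H\in h+H_j.$$
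\end{lemma}
\begin{proof}
Infinitely many elements of $R_0$ have their $F$-component in one compact set. Taking a difference gives $0\ne\eta\in R_0$ with $\|\eta^F\|\le1/2$. The submodule $\Lambda_j=\{n:n^H\in H_j\}$ has finite index in $\Lambda$, so $V=\Lambda_j+W$ for a bounded set $W$. Multiplying by $\eta^l$ gives $V=\Lambda_j+\eta^lW$. Choose $n_0$ with $n_0^H\in h+H_j$, apply this to $x-n_0$, and take the least $l\ge0$ with $2^{-l}\sup_{w\in W}\|w\|\le\delta$.
\end{proof}

In particular, for every $\varepsilon>0$ there is $b$ such that
\begin{equation} \label{E-dense}
X_0=\pi\big(B_E(b)+B(0,\varepsilon)\big).
\end{equation}

A \emph{box} in $E$ or $F$ is a product of half-open cubes in the archimedean factors and balls about $0$ in the others. Given a box $D\subseteq E$, fix a partition of $E$ into translates of $D$ which includes $D$. The images of these translates under $\alpha^{-t}$ are the \emph{$t$-tiles}.

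\begin{lemma} \label{L-tile}
For every nonempty open $U\subseteq X_0$ there are a box $D\subseteq B_E(1/2)$ and constants $\beta\in(0,1/2)$ and $s_0$ such that the following hold for all $s\ge s_0$, $x\in X_0$, $t\ge0$ and every $t$-tile $\Omega$.
\begin{enumerate}
\item The $(t+s)$-tiles meeting both $\Omega$ and its complement have total volume at most $\beta\vol(\Omega)$.
\item The $(t+s)$-tiles $\Omega'\subseteq\Omega$ with $\alpha^{t+s}(x+\pi\Omega')\subseteq U$ have total volume at least $2\beta\vol(\Omega)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Multiplication by $\alpha^{t+s}$ turns $\Omega$ into a translate of $\alpha^sD$. The points within a fixed distance of both $\alpha^sD$ and its complement have volume $o(\vol(\alpha^sD))$. This gives (1) for any $\beta>0$. If $D$ is small, then by \eqref{E-dense} there is $b$ such that, for every $x'\in X_0$, every translate of $B_E(b)$ contains a $0$-tile $D'$ with $x'+\pi D'\subseteq U$. Integrating over the translates of $B_E(b)$ which lie in $\alpha^{t+s}\Omega$ gives (2), with $\beta=\vol(D)/(4\vol(B_E(b)))$.
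\end{proof}

By the lemma, the points of a tile which are not in $U$ after $s_0$ further steps are covered by tiles of at most $1-\beta$ times its volume. Iterating, we get $K_1,\beta_1>0$, depending on $U$, such that for all $x$ and $t\ge 0$
\begin{equation} \label{E-tail}
\vol\{u\in B_E(3):\alpha^s(x+\pi u)\notin U\text{ for }1\le s\le t\}\le K_1e^{-2\beta_1t}.
\end{equation}

\section{Digit systems} \label{S-digit}

Choose $c_*\in F$ such that neither $c_*$ nor any $(\alpha^s-1)c_*$, $s\ge1$, is the $F$-component of an element of $\Lambda$. This excludes countably many points. For $0<\varepsilon<1/2$ let $C$ be the open ball of radius $\varepsilon$ about $c_*$. A pair $(r,n)$ with $r\ge0$ and $n\in\Lambda$ is \emph{admissible} if $\|\alpha^rc_*-n^F-c_*\|\le2\varepsilon$. This holds whenever $\alpha^rc-n^F\in C$ for some $c\in C$.

\begin{lemma} \label{L-nice}
If $\varepsilon$ is small, there is an open set $P$ with null boundary and $B_E(1)\subseteq P\subseteq B_E(2)$ such that:
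\begin{enumerate}
\item $\pi$ is injective on $P+C$, and $0$ is not in the closure of $Q:=\pi(P+C)$;
\item for every admissible $(r,n)$, the set $\alpha^{-r}(n^E+P)$ is contained in $P$ or disjoint from it.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose $s_1$ with $6\sum_{l\ge1}\theta^{ls_1}<1$, and put $d_j(u,u')=\|\alpha^{js_1}(u-u')\|$ on $E$. An admissible pair $(r,n)$ has \emph{center} $\alpha^{-r}n^E$ and \emph{generation} $\lfloor r/s_1\rfloor$.

If $\varepsilon$ is small, the centers of distinct pairs of generation $j$ are at $d_j$-distance greater than $6$. Indeed, suppose that $(r,n)$ and $(r+s,n')$ violate this, with $0\le s<s_1$. Then $n''=n'-\alpha^sn$ has $E$-component of norm at most $6\|\alpha\|^{s_1}$, and $F$-component within $4\varepsilon$ of $(\alpha^s-1)c_*$. Only finitely many elements of $\Lambda$ are in question, so for small $\varepsilon$ the $F$-component equals $(\alpha^s-1)c_*$. This forces $s=0$ and $n''=0$.

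Put $P_0=B_E(1)$. For $j\ge1$, obtain $P_j$ from $P_{j-1}$ by adding every open $d_j$-ball of radius $3$ about a center of generation $j$ which meets $P_{j-1}$. Put $P=\bigcup_jP_j$. By the choice of $s_1$, each point of $P$ is at $d_j$-distance less than $1$ from $P_j$. Thus $P\subseteq B_E(2)$. A ball of generation $j\ge 1$ which is not added misses $P_j$, so the concentric ball of radius $2$ misses $P$. Hence for every admissible $(r,n)\ne(0,0)$,
\begin{equation} \label{E-nice}
\alpha^{-r}(n^E+B_E(2))\text{ is contained in $P$ or disjoint from $P$.}
\end{equation}
In generation $0$ it is disjoint, since $(0,0)$ is admissible. This gives (2) and the injectivity in (1). The rest of (1) holds for small $\varepsilon$ by the choice of $c_*$. Finally, by \eqref{E-tail} applied to $U=Q$ and $x=\pi c_*$, the open sets in \eqref{E-nice} cover almost all of $B_E(3)$. So $\partial P$ is null.
\end{proof}

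Fix $C$ and $P$, and normalize so that $\vol(P)=1$.

\begin{definition}
A \emph{node} of $c\in C$ is a pair $(r,n)$ whose \emph{target} $\alpha^rc-n^F$ lies in $C$ and whose \emph{cell} $\alpha^{-r}(n^E+P)$ lies in $P$. We call $r$ its \emph{level}. The \emph{$r$-type} of $c$ is the set of its nodes of level at most $r$.
\end{definition}

By Lemma~\ref{L-nice}, for $u\in P$ we have $\alpha^r\pi(u+c)\in Q$ exactly when $u$ lies in the cell of a node of level $r$. Such a cell has volume $\lambda^{-r}$. The cells of the nodes of $c$ are nested or disjoint, so they form a tree, and the part of the tree below a node is a rescaled copy of the tree of its target.

At most exponentially many pairs of level at most $r$ occur as nodes. For each of them, being a node of $c$ means that every coordinate of $c$ lies in a certain ball of radius at least $\varepsilon$. So there is $K_2$ such that for all $r\ge1$ and $\delta>0$
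\begin{equation} \label{E-type}
\vol\{c\in C:\text{the $r$-type is not constant on }C\cap B(c,\delta)\}\le K_2^r\delta.
\end{equation}

The next proposition supplies a set of digits of exactly the right size, the same for every $c$.

\begin{proposition} \label{P-digit}
There are $\tau\in(0,1)$, $r_*\ge2$ and a set $\cA$ of \emph{letters} with durations $|a|\ge r_*$, and there is a \emph{digit} $n(c,a)\in\Lambda$ for each $c\in C$ and $a\in\cA$, such that:
\begin{enumerate}
\item $p(a)=\lambda^{-|a|}$ is a probability vector, and for $r\ge r_*$ the probability $q_r$ of duration $r$ satisfies $\tau2^{-r/16}\le q_r\le(1-\tau)^{r-r_*}$;
\item the pairs $(|a|,n(c,a))$ are nodes of $c$ with disjoint cells, and $n(c,a)$ depends only on $a$ and the $|a|$-type of $c$;
\item every node which is at least $r_*$ levels below its parent is one of these nodes or lies below one of them.
\end{enumerate}
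\end{proposition}
\begin{proof}
Let $K_1,\beta_1,s_0$ belong to $U=Q$. By Lemma~\ref{L-tile}(2) there is $\beta_2>0$ such that, for all $c$ and $t\ge s_0$, the cells of level $t$ have total volume at least $\beta_2$. Choose $t_0\ge s_0$ with $2K_1\sum_{t\ge t_0}e^{-\beta_1t}\le1/2$. Choose $\tau\in(0,1/4)$ with
$$(1-2\tau)^{-1}\le\min\{\lambda,e^{\beta_1},2^{1/16},2^{1/(2t_0)}\},\qquad(8t_0+2)\tau\le\beta_2/2.$$
Choose $r_*>2t_0$ with $\tau\lambda^{r_*}\ge1$ and $K_1e^{2\beta_1}\sum_{t\ge r_*}e^{-\beta_1t}\le\tau$. Put $v_r=1$ for $r<r_*$. For $r\ge r_*$ put
$$N_r=\lceil\tau\lambda^rv_{r-1}\rceil,\qquad q_r=N_r\lambda^{-r},\qquad v_r=v_{r-1}-q_r.$$
Inductively $\tau\lambda^rv_{r-1}\ge1$, so $\tau v_{r-1}\le q_r\le2\tau v_{r-1}$. Let $\cA$ have $N_r$ letters of duration $r$. Then (1) holds.

Fix $c$. We select $N_r$ nodes of level $r$ for $r=r_*,r_*+1,\dots$ in turn. A node is \emph{alive} if it is not strictly below a selected node, and \emph{forced} if it is at least $r_*$ levels below its parent. The alive cells of level $s<r$ have total volume at most $v_{s-1}\le(1-2\tau)^{s-r}v_{r-1}$. By \eqref{E-tail}, the alive forced cells of level $r$ have total volume at most
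$$\sum_{s\le r-r_*}v_{s-1}K_1e^{-2\beta_1(r-s-1)}\le\tau v_{r-1}\le q_r.$$

Next we bound all alive cells of level $r$ from below. The points outside the selected cells of level at most $r-2t_0$ have volume $v_{r-2t_0}\in[v_{r-1},2v_{r-1}]$. Those of them lying in no cell with level in $(r-2t_0,r-t_0]$ have volume at most
$$\sum_{s\le r-2t_0}v_{s-1}K_1e^{-2\beta_1(r-t_0-s)}\le v_{r-1}/2.$$
The others form a disjoint union of cells of level at most $r-t_0$, and cells of level $r$ fill at least the fraction $\beta_2$ of each. The cells selected at levels strictly between $r-2t_0$ and $r$ have volume at most $8t_0\tau v_{r-1}$. So the alive cells of level $r$ have volume at least $(\beta_2/2-8t_0\tau)v_{r-1}\ge q_r$.

We can therefore select all alive forced nodes of level $r$ and enough further alive ones to reach $N_r$. Make this choice, and match the selected nodes with the letters, by a fixed enumeration of $\Lambda$. Then (2) and (3) hold.
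\end{proof}

By (1) and (2), the selected cells partition $P$ up to a null set. A point of $X$ lying over $Q$ is uniquely of the form $x=\tilde\pi(u+c)+h$ with $(u,c,h)\in P\times C\times H$, and $\mu_X$ is a product measure in these coordinates. We call $\xi=(c,h)$ the \emph{carry} of $x$. If $u$ lies in the cell of the letter $a$ and $n=n(c,a)$, then $T^{|a|}x$ lies over $Q$ and has coordinates $\alpha^{|a|}u-n^E$ and
\begin{equation} \label{E-carry}
g_a(\xi)=\big(\alpha^{|a|}c-n^F,\ \alpha^{|a|}h-n^H\big).
\end{equation}
Repeating this gives the \emph{expansion} of $x$. The times at which its letters end are called \emph{stops}.

A word $w$ in $\cA$ has a duration $|w|$, a probability $p(w)=\lambda^{-|w|}$, a cell, and a digit $n(c,w)$ for which \eqref{E-carry} holds with $w$ in place of $a$. Distinct words of equal duration have distinct digits. We also write $g_w(c)$ for the first component of $g_w(\xi)$.

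Put $U_*=Q\setminus\bigcup_{0<s<r_*}\alpha^s\overline Q$. This open set is nonempty, because points near $0$ avoid $\overline Q$ for a long time, almost all of them enter $Q$ later, and $\partial Q$ is null. By Proposition~\ref{P-digit}(3), \emph{an expansion stops at every later time at which the orbit lies over $U_*$}. Fix nonempty open sets $P'\subseteq P$, $O\subseteq C$ and $\varepsilon_*>0$ with
$$O+B(0,\varepsilon_*)\subseteq C,\qquad\pi\big(P'+O+B(0,\varepsilon_*)\big)\subseteq U_*.$$

Almost every orbit passes over $U_*$ at arbitrarily negative times. The expansions started at these times are consistent. So almost every $x$ has a two-sided expansion, and it depends finitarily on $x$.

\begin{lemma} \label{L-iid}
There is a Borel set $C_1$ with $O\subseteq C_1\subseteq C$ such that, up to a null set, $x$ has a stop at time $0$ exactly when it lies over $Q$ with $c\in C_1$. Given a stop at time $0$, the carry determines all earlier letters and carries, and the later letters are independent of it and of each other, with law $p$. Moreover, there are $\gamma\in(0,1/2]$ and $K$ such that the next letter $a$ satisfies
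\begin{equation} \label{E-stable}
\Pb\big(n(\cdot,a)\text{ is not constant on }C\cap B(c,\delta)\big)\le K\delta^\gamma\quad\text{for all }\delta>0.
\end{equation}
\end{lemma}
\begin{proof}
Suppose that $\alpha^{-s}\pi(u+c)\in Q$ for one $u\in P$. By Lemma~\ref{L-nice}(2) this holds for every $u\in P$, with the same carry and the same node. So the past of the expansion does not depend on $u$, and given a stop at time $0$, the coordinate $u$ is uniform on $P$ and independent of the carry. This proves the first two assertions. By \eqref{E-type}, the probability in \eqref{E-stable} is at most $K\sum_rq_r(K_2^r\delta)^\gamma$, and the sum converges for small $\gamma$.
\end{proof}

The last lemma of this section finds many words whose digits differ by prescribed amounts, without using long letters. From now on $D,\beta,s_0$ belong to $U=\pi(P'+O)$.

\begin{lemma} \label{L-steer}
Let $s\ge s_0$ and let $\ell$ be a positive multiple of $s$. Let $\cE\ni0$ be a set of at most $J$ elements $e\in\Lambda$ with $\|e^F\|\le\varepsilon_*$ and $\|\alpha^{-\ell}e^E\|\le1/2$. Let $\cW$ be the set of words of duration $\ell$ whose letters have duration at most $Js$. For every $c\in C$, the words $w\in\cW$ with $n(c,w)+\cE\subseteq n(c,\cW)$ have total probability at least $\vol(D)(2\beta)^{\ell/s}$.
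\end{lemma}
\begin{proof}
For $u\in D$ and $e\in\cE$, the point $x_e=\pi(u+\alpha^{-\ell}e^E+c)$ lies in $Q$. Assign the elements of $\cE$ cyclically to the times $s,2s,\dots,\ell$, with $0$ assigned to $\ell$. By repeated use of Lemma~\ref{L-tile}(2), the $u\in D$ for which $\alpha^tx_e\in\pi(P'+O)$ whenever $e$ is assigned to $t$ have volume at least $\vol(D)(2\beta)^{\ell/s}$. For such $u$, write $\alpha^\ell(u+c)=n+u'+c'$ with $n\in\Lambda$, $u'\in P'$ and $c'\in O$. Then
$$\alpha^\ell(u+\alpha^{-\ell}e^E+c)=(n+e)+u'+(c'-e^F).$$
So the expansion of $x_e$ stops at time $\ell$ with digit $n+e$. It also stops at every time to which $e$ is assigned, so its word lies in $\cW$.
\end{proof}

\section{Bernoullicity} \label{S-Bernoulli}

This section proves Theorem~\ref{T-field}. The letters are already independent, but in general they do not determine the carry. The following example, which is not used in the proof, shows the remedy.

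\begin{example}
Let $\alpha=2$ and $M=\Qb$, and code $X_0$ by ordinary binary digits. A word of length $r$ with digit $n$ sends $h\in H$ to $2^rh-n^H$. This map is a bijection, so the words never reveal $h$, even modulo $3$. Now take two words $w,w'$ of equal length whose digits are not congruent modulo $3$, and exchange their names whenever $h$ lies in one chosen class modulo $3$. The names are still independent with the same law. But under the name $w$, the chosen class now merges with another one. Rare exchanges of this kind, for larger and larger moduli, reveal all of $h$.
\end{example}

When $F_c\ne0$ there is a further difficulty. Nearby carries occasionally receive different digits and then separate, so they have to be brought together faster than this happens.

\begin{definition}
A \emph{recoding} consists of a set $\cB$ of words, called \emph{blocks}, and duration-preserving permutations $\sigma_\xi$ of $\cB$ for $\xi\in C\times H$, such that:
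\begin{enumerate}
\item no block is a proper prefix of another, and $\sum_{y\in\cB}p(y)=1$;
\item the durations of blocks have exponential tails and greatest common divisor $1$;
\item some letter occurs in blocks only as the last letter;
\item for each $y$, the map $\xi\mapsto\sigma_\xi(y)$ is Borel and is locally constant on an open conull set.
\end{enumerate}
We put $G_y(\xi)=g_{\sigma_\xi(y)}(\xi)$.
\end{definition}

By (1) and (3), the expansion of almost every $x$ splits into blocks in a way that depends finitarily on $x$. Whether a block starts at time $0$ is decided by the earlier letters. So this event has the form $c\in C_2$ for some $C_2\subseteq C_1$. Let $\Pb$ be $\mu_X$ conditioned on it. Let $w_k$, $k\in\Zb$, be the blocks and $\xi_k=(c_k,h_k)$ the carries at their starts. Define the \emph{names} $y_k=\sigma_{\xi_k}^{-1}(w_k)$. The process $(\xi_k,y_k)$ is stationary under $\Pb$, and $\xi_{k+1}=G_{y_k}(\xi_k)$. Since $\sigma_\xi$ preserves $p$, Lemma~\ref{L-iid} shows that $y_k$ has law $p$ and is independent of $(\xi_j)_{j\le k}$ and $(y_j)_{j<k}$.

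The theorem rests on the following lemma. Diameters refer to any compatible metric on $\overline C\times H$.

\begin{lemma} \label{L-key}
There is a recoding for which, with positive probability,
$$\diam G_{y_{k-1}}\cdots G_{y_0}(C\times H)\to0\qquad\text{as }k\to\infty.$$
\end{lemma}

We first deduce the theorem from it.

\begin{proof}[Proof of Theorem~\ref{T-field}]
The sets $G_{y_{k-1}}\cdots G_{y_{k-l}}(C\times H)$ contain $\xi_k$ and decrease with $l$. Let $\Delta_k$ be the limit of their diameters. The sequence $(\Delta_k)$ is stationary and ergodic, and by Lemma~\ref{L-key} it tends to $0$ with positive probability. Hence $\Delta_k=0$ almost surely.

Recording at each time the name of the current block and the position within it gives a finitary factor map from $X$ onto the tower over $(\cB,p)$. Since $\Delta_k=0$, each $\xi_k$ is a continuous function of the names on a conull set. By \eqref{E-type} and condition (4), so are the blocks $w_k$ and their digits. These determine a nested sequence of cells, with diameters tending to $0$, which contain the coordinate $u$. So the factor map has a finitary inverse. There are at most $\lambda^\ell$ blocks of duration $\ell$, so (R) applies.
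\end{proof}

It remains to construct the recoding and prove Lemma~\ref{L-key}.

Identify $F_c$ with $\Rb^m$ by taking real and imaginary parts; $m=0$ is allowed. Fix an integer $N\ge\max\{5000(2m+1),88/\gamma\}$, and put
$$\rho_i=2^{-i},\qquad\delta_i=\rho_i^N,\qquad J=\max\{2,8^{Nm}\}.$$
Choose $L$ such that for all $i\ge1$ and $\ell\ge Li$,
\begin{equation} \label{E-L}
\theta^\ell2^i\delta_{i+4}^{-\kappa}\le1/2,\qquad\theta^\ell\le\delta_{i+3},\qquad J\lambda^{-\ell}\le\delta_i\rho_i^2/4.
\end{equation}
Choose $s\ge s_0$ with $(2\beta)^{L/s}\ge2^{-1/8}$, and let $\ell_i$ be the least multiple of $s$ that is at least $Li$. Put $\varepsilon_1=\vol(O)/(4\vol(C))$. By Proposition~\ref{P-digit}(1) we can choose $i_0>r_*$ such that $\sum_{i\ge i_0}q_{2i}\ell_i\le\varepsilon_1$ and, for all $i\ge i_0$,
\begin{equation} \label{E-i0}
2\delta_i\le\varepsilon_*,\qquad K^{(0)}\le2^i,\qquad q_{2i}\vol(D)(2\beta)^{\ell_i/s}>3J\rho_i.
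\end{equation}

The remaining choices depend on a small number $\psi_1>0$, to be fixed at the end. Below, $K$ denotes constants which depend neither on $\psi_1$ nor on these choices. Put $b_j=[H:H_j]$ and choose $i_0<i_1<i_2<\cdots$ such that for $j\ge1$
\begin{equation} \label{E-ij}
K^{(j)}\le2^{i_j/16},\qquad8b_j^2\le2^{i_j/8},\qquad3\rho_{i_1}^{5/8}\le\psi_1/2.
\end{equation}

Put $\delta_*=\frac12(\psi_1/2)^N$. Choose finitely many disjoint open balls $O_l\subseteq O$ such that every $B(c,\delta_*)$ with $c\in O$ contains one of them. By Lemma~\ref{L-tile}(2), applied to the sets $\pi(P'+O_l)$, there is $\ell_\circ$ such that for all $c$ and $l$ some word $w$ of duration $\ell_\circ$ has $g_w(c)\in O_l$. Fix distinct words $w^l$ of this duration. Choose permutations $\varrho_c$ of the words of duration $\ell_\circ$ with $g_{\varrho_c(w^l)}(c)\in O_l$ for all $l$. We let $\varrho_c$ depend only on the $\ell_\circ$-type of $c$ and on which targets of level $\ell_\circ$ lie in which $O_l$. As in \eqref{E-type}, these data are constant on $C\cap B(c,\delta)$ except for a set of $c$ of volume at most $K'\delta$, for some $K'$. Choose an odd $r_\circ>r_*+1$ with
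$$q_{r_\circ}\ell_\circ\le\varepsilon_1,\qquad2K'q_{r_\circ}\le\vol(C_1).$$

A block is formed by reading letters as follows. Let $a$ be the first letter.
\begin{itemize}
\item If $|a|=2i$ with $i\ge i_0$, read on until the letters after $a$ have total duration at least $\ell_i$, or one of them has duration greater than $Js$. If the total is exactly $\ell_i$, we speak of an \emph{$i$-block}.
\item If $|a|=r_\circ$, read on until the letters after $a$ have total duration at least $\ell_\circ$. If it is exactly $\ell_\circ$, we speak of a \emph{starting block}.
\item Otherwise $a$ alone is a block.
\end{itemize}
Conditions (1) and (2) follow from Proposition~\ref{P-digit}(1), since $\ell_i=O(i)$ and the letters of durations $r_*$ and $r_*+1$ are blocks. Any letter of large odd duration satisfies (3). By Kac's formula, $\vol(C_1)/\vol(C_2)$ is the mean number of letters in a block, which is at most $1+2\varepsilon_1\le2$. Hence $c_0$ has density at most $2/\vol(C_1)$, and
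\begin{equation} \label{E-O}
\Pb(c_0\in O)\ge\frac{\vol(O)-2\varepsilon_1\vol(C)}{\vol(C)}=2\varepsilon_1.
\end{equation}
On starting blocks put $\sigma_\xi(aw)=a\varrho_{g_a(c)}(w)$. Then
\begin{equation} \label{E-start}
G_{aw^l}(C\times H)\subseteq O_l\times H.
\end{equation}

Call $(c,y)$ \emph{$\delta$-unstable} if $n(\cdot,y)$ is not constant on $C\cap B(c,\delta)$, or if $y$ is a starting block and $c'\mapsto n(c',\sigma_{(c',h)}(y))$ is not constant there.

\begin{lemma} \label{L-unstable}
For all $\delta\in(0,1)$, the pair $(c_0,y_0)$ is $\delta$-unstable with probability at most $K\delta^\gamma$.
\end{lemma}
\begin{proof}
The pair has the law of $(c_0,w_0)$. On a set where its digit is constant, $g_a$ does not increase distances. So if $n(\cdot,w_0)$ is not constant on the ball, then the event in \eqref{E-stable} occurs at one of the letters of $w_0$. By Kac's formula this has probability at most twice that in \eqref{E-stable}. For a starting block $aw$ there is one more possibility, that $g_a(c_0)$ lies in the set of volume $K'\delta$ above. It has probability at most $\min\{q_{r_\circ},2K'\delta/\vol(C_1)\}\le\delta^{1/2}$.
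\end{proof}

We now define $\sigma_\xi$ on the $i$-blocks, for $i\ge i_0$. They have duration $r_i=2i+\ell_i$. Partition $F$ into translates of a box with side length or radius $\rho_i^{N/8}$ in each factor, and call their nonempty intersections with $C$ the \emph{$i$-cubes}. An $i$-block is \emph{steady} on an $i$-cube if its digit is constant there. The cube is \emph{good} if the $i$-blocks which are not steady on it have total probability at most $\rho_i$, and \emph{bad} otherwise. By Lemma~\ref{L-unstable} and Markov's inequality,
\begin{equation} \label{E-bad}
\Pb(c_0\text{ lies in a bad $i$-cube})\le K\rho_i^{\gamma N/8-1}\le K\rho_i^{10}.
\end{equation}

Use Lemma~\ref{L-dense}, with $\delta=\delta_{i+4}$, to choose two kinds of elements of $\Lambda$.
\begin{itemize}
\item For $\ba\in\{0,\dots,8^N-1\}^m\subseteq F_c$, choose $e_\ba$ with $e_{\mathbf 0}=0$, with $\|e_\ba^F+\delta_{i+3}\ba\|\le\delta_{i+4}$, and with $e_\ba^H\in H_j$ whenever $i_j\le16i$.
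\item If $i=i_j$ with $j\ge1$, consider each ordered pair $(\Gamma,\Gamma')$ of distinct $H_j$-cosets lying in one $H_{j-1}$-coset. Choose $e_{\Gamma\Gamma'}$ with $F$-component of norm at most $\delta_{i+4}$ and $H$-component in $\alpha^{r_i}(\Gamma-\Gamma')$.
\end{itemize}
All these elements satisfy $\|e^F\|\le2\delta_i$. By \eqref{E-L}--\eqref{E-ij}, we can take them to satisfy $\|\alpha^{-\ell_i}e^E\|\le1/2$.

Fix an $i$-cube. A \emph{rounding family} is a family $(y^\ba)$ of steady $i$-blocks whose digits on the cube are $n+e_\ba$ for some $n$. A \emph{merging family} for $(\Gamma,\Gamma')$ is a pair $(y,y')$ of steady $i$-blocks with digits $n$ and $n+e_{\Gamma\Gamma'}$.

\begin{lemma} \label{L-family}
On a good $i$-cube one can choose pairwise disjoint families as follows. The number of rounding families is a multiple of $1/\delta_i$, and their total probability lies in $[\rho_i/2,\rho_i]$. If $i=i_j$, then for each pair $(\Gamma,\Gamma')$ the merging families have total probability in $[\rho_i/(2b_j^2),\rho_i/b_j^2]$.
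\end{lemma}
\begin{proof}
By the last inequality in \eqref{E-L}, there are numbers of families meeting these requirements. Choose the families one at a time. At each moment, the blocks which are not steady or are already used have probability at most $3\rho_i$. Fix $c$ in the cube, and let $\cE$ be $\{e_\ba\}_\ba$ or $\{0,e_{\Gamma\Gamma'}\}$. Apply Lemma~\ref{L-steer} at $g_a(c)$ for each letter $a$ of duration $2i$. By \eqref{E-i0}, the $i$-blocks $y$ such that every element of $n(c,y)+\cE$ is the digit at $c$ of an $i$-block have probability greater than $3J\rho_i$. Each unavailable block spoils at most $J$ of these candidates. So one candidate remains.
\end{proof}

Choose such families on each good cube, and none on the bad ones. Give each rounding family an \emph{offset} $o\in\{0,\delta_i,2\delta_i,\dots,1-\delta_i\}$, using all offsets equally often on each cube.

Let $\xi=(c,h)$, and use the families of the $i$-cube containing $c$. On a merging family for $(\Gamma,\Gamma')$, let $\sigma_\xi$ exchange $y$ and $y'$ if $h\in\Gamma$, and fix them otherwise. For a rounding family with offset $o$, let $x_1(c),\dots,x_m(c)$ be the coordinates of $\alpha^{r_i}c$ in $F_c$, and put
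$$\bb_\nu(c)=\lfloor x_\nu(c)/\delta_{i+3}+o\rfloor,\qquad\sigma_\xi(y^\ba)=y^{\ba'},\quad\text{where }\ba'\equiv\ba-\bb(c)\pmod{8^N}.$$
All remaining blocks are fixed. Condition (4) is clear, so we have a recoding.

To measure uncertainty about the carry, consider a set $U\subseteq C\times H$ whose projection $U^F$ to $C$ has positive volume. Let $m_j(U)$ be the number of $H_j$-cosets meeting its projection to $H$. Put
$$\phi(U)=(\diam U^F)^{1/N},\qquad\Theta(U)=\sum_{j\ge1}(m_j(U)-1)\rho_{i_j}^{3/4},\qquad\Psi=\phi+\Theta.$$
By \eqref{E-ij}, the terms of $\Theta$ with $i_j\ge i$ add up to at most $3\rho_i^{5/8}$. If $\Psi(U_k)\to0$, then $\diam U_k\to0$.

For $0<\psi<1$, call $(c,y)$ \emph{$\psi$-exceptional} if $c$ lies in a bad $i$-cube for some $i$ with $\rho_i\le4\psi$, or if one of the following holds for some $\phi\in(0,\psi]$:
\begin{enumerate}
\item[(a)] $(c,y)$ is $\phi^N$-unstable;
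\item[(b)] $B(c,\phi^N)$ meets two $i$-cubes, for some $i$ with $\rho_i\ge\phi^4$;
\item[(c)] $y$ lies in a rounding family of the $i$-cube containing $c$, where $\rho_i>\phi^{1/2}$, and $\bb$ is not constant on $B(c,\phi^N)$.
\end{enumerate}

\begin{lemma} \label{L-exc}
The pair $(c_0,y_0)$ is $\psi$-exceptional with probability at most $K\psi^{10}$.
\end{lemma}
\begin{proof}
Bad cubes are handled by \eqref{E-bad}. Restrict $\phi$ to a range $(\psi'/2,\psi']$. Then (a) has probability at most $K\psi'^{\gamma N}$. Since $c_0$ has bounded density, (b) has probability at most $K\sum_i\psi'^N\rho_i^{-N/8}\le K\psi'^{N/2}$, the sum being over $\rho_i\ge(\psi'/2)^4$. For a fixed offset, $\bb$ is nonconstant on $B(c_0,\psi'^N)$ with probability at most $K\psi'^N/\delta_i$, because $\alpha$ is an isometry of $F_c$. The offsets are used equally often on each cube, so we may average over them. Summing over $\rho_i>(\psi'/2)^{1/2}$ bounds the probability of (c) by $K\psi'^{N/2}$. Now sum over $\psi'=\psi,\psi/2,\dots$.
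\end{proof}

The next estimate takes the place of the carry inequality of \cite{LL21}.

\begin{lemma} \label{L-drift}
There are $\psi_0,\kappa_0\in(0,1)$, independent of $\psi_1$, with the following property. Let $(c,h)\in U$ and $\Psi=\Psi(U)\le\psi_0$. Then
$$\sum_yp(y)\,\Psi(G_y(U))\le\Psi-\kappa_0\Psi^4,$$
where the sum is over the $y$ for which $(c,y)$ is not $\Psi$-exceptional.
\end{lemma}
\begin{proof}
Write $\phi=\phi(U)$ and $\Theta=\Theta(U)$, and let $\phi',\Theta'$ be the values for $G_y(U)$. We may assume that some $y$ is not exceptional. Then $U^F$ lies in one $i$-cube whenever $\rho_i\ge\phi^4$, and the $i$-cube containing $c$ is good whenever $\rho_i\le4\Psi$. We bound $\phi'+\Theta'$ for nonexceptional $y$, and then average the bounds over all $y$. This is legitimate because the bounds are nonnegative.

If the digit used by $G_y$ is constant on $U$, then $\phi'\le\phi$ and $\Theta'=\Theta$. This covers all nonexceptional $y$ outside the following three cases.

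\emph{Case 1: $y$ is an $i$-block with $\rho_i<\phi^4$.} At each point of $U$, the digit used differs from the constant $n(\cdot,y)$ by an element whose $F$-component has norm at most $4\delta_i$, and whose $H$-component lies in $H_j$ for all $j$ with $i_j<i$. So $\phi'\le\phi+2\phi^4$ and $\Theta'\le\Theta+3\phi^{5/2}$.

\emph{Case 2: $y=y^\ba$ lies in a rounding family, and $\phi^4\le\rho_i\le\phi^{1/2}$.} The numbers $m_j$ with $i_j\le16i$ do not change, so $\Theta'\le\Theta+3\rho_i^{10}\le\Theta+3\phi^5$.

Say that $U$ is \emph{finely cut} if $\bb$ is not constant on $U^F$, and \emph{coarsely cut} if $\bb+\ba'$ is not constant on $U^F$. Here $\bb_\nu+\ba'_\nu$ is the least integer at least $\bb_\nu$ which is congruent to $\ba_\nu$ modulo $8^N$. Given that $y$ lies in a rounding family of $i$-blocks, $\ba$ and $o$ are independent and uniform. Each $x_\nu$ varies by at most $\phi^N$ on $U^F$, and $\delta_i\le\phi^N/\delta_i$. So the conditional probabilities of a fine and of a coarse cut are at most $2m(\phi/\rho_{i+3})^N$ and $2m(\phi/\rho_i)^N$ respectively.

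If there is no fine cut, then $\phi'\le\phi$. In any event $\phi'^N\le\phi^N+4\delta_i$. Suppose that there is no coarse cut. Then
$$x_\nu+\delta_{i+3}\ba'_\nu=\delta_{i+3}\big(\{x_\nu/\delta_{i+3}+o\}-o+\bb_\nu+\ba'_\nu\big)$$
stays in an interval of length $\delta_{i+3}$, where the braces denote the fractional part. Up to a constant and an error of at most $\delta_{i+4}$, this is the $\nu$-th coordinate of the image under $G_y$. The $F_s$-component of the image has diameter at most $\theta^{\ell_i}+2\delta_{i+4}$. Thus $\phi'^N\le3\delta_{i+3}$.

Consequently $\phi$ increases by at most $f(\rho_i)$ at a coarse cut, and by at most $f(\rho_{i+3})$ at any other fine cut, where
$$f(\rho)=(\phi^N+4\rho^N)^{1/N}-\phi\le\frac{4\phi}N(\rho/\phi)^{N/2}.$$
We used that $(1+x)^{1/N}-1\le2\sqrt x/N$, which follows from the convexity of $t\mapsto(1+x)^t$. Since $\rho_i=8\rho_{i+3}$, the mean increase of $\phi$ from all these $i$ is at most
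$$9\sum_i\rho_i\min\{1,2m(\phi/\rho_i)^N\}f(\rho_i)\le\frac{36(2m+1)\phi^2}N\sum_i\min\Big\{\frac{\rho_i}\phi,\frac\phi{\rho_i}\Big\}\le\frac{\phi^2}{32}.$$

Now take the $i$ with $2\phi\le\rho_i<4\phi$. It belongs to this case if $\psi_0$ is small. Its rounding families have probability at least $\phi$, and a coarse cut has conditional probability at most $1/2$. Without a coarse cut, $\phi'\le3^{1/N}\rho_i/8\le3\phi/4$. This gives a mean decrease of at least $\phi^2/8$. For small $\psi_0$, Cases 1 and 2 together lower the mean of $\Psi$ by at least $\phi^2/16$.

\emph{Case 3: $y$ lies in a merging family of $i_k$-blocks, and $\rho_{i_k}\ge\phi^4$.} On $U$, the $H$-component of $G_y$ is a function of $h$ alone. It induces a map on $H/H_j$ for every $j$: for $j\ge k$ because $\Gamma$ is a union of $H_j$-cosets, and for $j<k$ because $e_{\Gamma\Gamma'}^H\in H_{k-1}$. So no $m_j$ increases. If $m_k(U)=1$, the digit used is constant. Otherwise $\phi'\le\phi+\rho_{i_k}$.

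Let $j$ be least with $m_j(U)>1$, and put $\rho=\rho_{i_j}$; put $\rho=0$ if there is no such $j$. Then $\Theta\le3\rho^{5/8}$. If $\rho<\phi^4$, Case 3 causes no increase. Suppose that $\rho\ge\phi^4$. The mean increase of $\phi$ in Case 3 is at most $\sum_{k\ge j}\rho_{i_k}^2\le\frac43\rho^2$. The set $U$ meets two $H_j$-cosets $\Gamma,\Gamma'$ lying in one $H_{j-1}$-coset, and the $i_j$-cube is good because $\rho\le\Theta$. If $y$ is the first member of a merging family for $(\Gamma,\Gamma')$, then these two cosets have the same image, and $\Theta$ drops by at least $\rho^{3/4}$. This has probability at least $\rho/(4b_j^2)\ge2\rho^{9/8}$. So Case 3 lowers the mean of $\Psi$ by at least $\frac23\rho^2$.

If $\rho<\phi^4$ then $\Theta^4\le81\phi^2$, and in any event $\Theta^4\le81\rho^2$. So the total decrease is at least a fixed multiple of $\phi^4+\Theta^4\ge\Psi^4/8$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{L-key}]
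Put $U_0=(C\cap B(c_0,\delta_*))\times H$ and $U_{k+1}=G_{y_k}(U_k)$. Then $\xi_k\in U_k$ and $\Psi(U_0)\le\psi_1$. Each $G_y$ agrees with invertible affine maps on finitely many pieces, so $U_k^F$ has positive volume. Let $\zeta$ be the first $k$ such that $\Psi(U_k)>\psi_0$ or $(c_k,y_k)$ is $\Psi(U_k)$-exceptional. Put $Z_k=\Psi(U_k)$ for $k\le\zeta$ and $Z_k=0$ for $k>\zeta$. These variables are uniformly bounded. After decreasing $\kappa_0$, Lemma~\ref{L-drift} gives
$$\Eb(Z_{k+1}\mid\xi_0,y_0,\dots,y_{k-1})\le Z_k-\kappa_0Z_k^4.$$
By Jensen's inequality $\Eb Z_{k+1}\le\Eb Z_k-\kappa_0(\Eb Z_k)^4$. Hence $\Eb Z_k\le K(k+k_0)^{-1/3}$, where $k_0=\psi_1^{-3}$. Apply the maximal inequality for nonnegative supermartingales on each range $2^lk_0\le k+k_0<2^{l+1}k_0$. It shows that, with probability at least $1-Kk_0^{-1/6}$,
$$Z_k\le(k+k_0)^{-1/6}\qquad\text{for all }k\ge0.$$
By stationarity and Lemma~\ref{L-exc}, the probability that some $(c_k,y_k)$, $k\ge0$, is $(k+k_0)^{-1/6}$-exceptional is at most $K\sum_k(k+k_0)^{-5/3}\le Kk_0^{-2/3}$.

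Now fix $\psi_1$ so small that $k_0^{-1/6}\le\psi_0$ and the two error probabilities add up to at most $\varepsilon_1$. Outside the two error events, $\zeta=\infty$ and $\Psi(U_k)\to0$. By \eqref{E-O}, with positive probability we have both $c_0\in O$ and $\diam U_k\to0$. The names $y_0,y_1,\dots$ are independent of $c_0$, and $B(c_0,\delta_*)$ contains some $O_l$. So there is $l$ for which $\diam G_{y_{k-1}}\cdots G_{y_0}(O_l\times H)\to0$ with positive probability. Placing the name $aw^l$ in front and using \eqref{E-start} finishes the proof.
\end{proof}

\section{Splitting} \label{S-splitting}

Groups carry translation-invariant metrics $d$ in this section. An automorphism $T$ of $Z$ has \emph{specification} if for every $\varepsilon>0$ there is $g$ with the following property. Given finitely many finite intervals $I_l\subseteq\Zb$ at mutual distance at least $g$, and points $x_l\in Z$, some $x\in Z$ satisfies $d(T^tx,T^tx_l)<\varepsilon$ for all $l$ and all $t\in I_l$. No periodicity is required.

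\begin{lemma} \label{L-spec}
The dual of a basic module has specification.
\end{lemma}
\begin{proof}
Specification passes to quotient groups. It also passes to inverse limits, since one can shadow in a sufficiently fine quotient and lift. A finitely generated submodule of $\Qb(z)$ or $\Kb$ lies in a multiple of $R$ or $R_0$. So it suffices to treat the full shift $(\Rb/\Zb)^\Zb$, where the claim is clear, and $X_0$.

Let $b$ be as in \eqref{E-dense}, and let $t_1<t_2<\cdots$ be the left endpoints of the intervals. Start with $x=x_1$. For $l=2,3,\dots$ in turn, add to $x$ an element $\pi(\alpha^{-t_l}u_l)$ with $u_l\in B_E(b)$, chosen so that $\alpha^{t_l}(x-x_l)\in\pi B(0,\varepsilon)$. This error does not grow during $I_l$. The later corrections contribute at most $b\sum_{k\ge1}\theta^{kg}$ on $I_l$, which is small for large $g$.
\end{proof}

We shall use a simple selection principle. Suppose that each point of a subset of $Y$ has a relative neighborhood on which some continuous choice meets a given requirement. Cover the subset by countably many balls with null boundaries that are subordinate to these neighborhoods, and at each point use the first ball containing it. This gives a finitary choice which meets the requirement.

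\begin{lemma} \label{L-section}
Every quotient map $\varpi:X\to Y=X/Z$ of compact metrizable abelian groups has a finitary section.
\end{lemma}
\begin{proof}
Give $Y$ the quotient metric. We construct maps $s_n:Y\to X$, locally constant off a null set, with $d(\varpi s_n(y),y)<2^{-n}$ and $d(s_{n+1}(y),s_n(y))<2^{-n}$. Given $s_n$ and $y$, some point of $\varpi^{-1}(y)$ is within $2^{-n}$ of $s_n(y)$, and it serves as the value of $s_{n+1}$ near $y$. So the selection principle applies, and it gives $s_1$ in the same way. The uniform limit of the $s_n$ is the required section.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T-split}]
Let $s$ be a finitary section of $\varpi:X\to Y$. Choose an open neighborhood $U$ of $0$ in $Y$ with null boundary and $\mu_Y(U)<1$. Choose $g_1<g_2<\cdots$ such that $g_n$ is a specification gap of $Z$ for $\varepsilon=2^{-n}$. Let $Y_n$ be the set of points which do not lie in a run of at least $g_n$ consecutive visits to $U$. The sets $Y_n$ increase and have null boundaries. Their complements have positive measure, because $0$ is fixed. By ergodicity their union is conull. Call a maximal orbit segment in $Y_n$ an \emph{$n$-column}. Almost all columns are finite, and their shapes are locally constant off a null set.

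We construct finitary sections $\sigma_n$ on $Y_n$ which are equivariant along $n$-columns and satisfy $d(\sigma_{n+1},\sigma_n)<2^{-n}$ on $Y_n$. For $\sigma_1$, use $s$ at the first point of each column and extend equivariantly.

Given $\sigma_n$, let $y$ be the first point of an $(n+1)$-column. The $n$-columns inside it are separated by gaps of length at least $g_n$. Along each of them, $\sigma_n(T^ty)-T^ts(y)$ is an orbit segment in $Z$. By specification there is $x\in Z$ with
$$d\big(T^t(s(y)+x),\sigma_n(T^ty)\big)<2^{-n}$$
at all times $t$ in these $n$-columns. These are finitely many strict inequalities, so the same $x$ works for all nearby $y$ in a conull set. Use the selection principle to choose $x=x(y)$, put $\sigma_{n+1}(y)=s(y)+x(y)$, and extend equivariantly along the column.

The sections converge uniformly on each $Y_n$, off a null set. Their limit $\sigma$ is therefore a finitary equivariant section. The map $(y,x)\mapsto\sigma(y)+x$ sends $\mu_Y\times\mu_Z$ to $\mu_X$, and it has the finitary inverse $x\mapsto(\varpi x,x-\sigma(\varpi x))$.
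\end{proof}

\begin{corollary} \label{C-product}
Let $M$ be the union of a chain $M_1\subset M_2\subset\cdots$ of countable modules with basic quotients, where $\widehat{M_1}$ is nontrivial and ergodic. Then
$$\widehat M\cong\widehat{M_1}\times\prod_{n\ge1}\widehat{M_{n+1}/M_n}.$$
\end{corollary}
\begin{proof}
Each $z^k-1$ is injective on $M_1$ and on the quotients, so every $\widehat{M_n}$ is ergodic. By Lemma~\ref{L-spec} and Theorem~\ref{T-split}, $\widehat{M_{n+1}}\cong\widehat{M_n}\times\widehat{M_{n+1}/M_n}$ over $\widehat{M_n}$. These isomorphisms are compatible, so they pass to the inverse limit.
\end{proof}

\section{General groups} \label{S-general}

One kind of basic module is not covered by Theorem~\ref{T-field}. We treat it by splitting off a Bernoulli factor and using that factor to supply markers.

\begin{lemma} \label{L-marker}
If $M$ is a nonzero submodule of $\Qb(z)$ and $W$ is a nontrivial Bernoulli shift on a finite alphabet, then $W\times\widehat M\cong\Bb_\infty$.
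\end{lemma}
\begin{proof}
Let $f_1,f_2,\dots$ be nonzero generators of $M$. For a finite interval $I\subseteq\Zb$, let $M_n(I)$ be the subgroup generated by the $z^tf_k$ with $k\le n$ and $t$ within distance $n$ of $I$. Multiply by a common denominator of $f_1,\dots,f_n$ and compare supports. This shows that there is $g_n$ such that the sum of the groups $M_n(I)$, over any intervals at mutual distance at least $g_n$, is direct. We take $g_n$ strictly increasing.

Fix a letter of $W$, and delete from $\Zb$ all runs of this letter of length at least $g_n$. Call the remaining maximal intervals the \emph{$n$-intervals}. Almost surely they are finite, each lies in an $(n+1)$-interval, and each integer lies in an $n$-interval for large $n$.

For an $n$-interval $I$, let $M_n'(I)$ be the direct sum of the groups $M_{n-1}(I')$ over the $(n-1)$-intervals $I'\subseteq I$, with $M_1'(I)=0$. The group $M_n(I)$ contains an element whose degree exceeds that of every element of $M_n'(I)$. So the dual $Z_{n,I}$ of $M_n(I)/M_n'(I)$ is a compact Lie group of positive dimension. By Lemma~\ref{L-section}, a character of $M_n(I)$ is finitarily equivalent to a pair consisting of its restriction to $M_n'(I)$ and an element $\zeta_{n,I}\in Z_{n,I}$.

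Apply this to the restrictions of a Haar distributed $x\in\widehat M$. Because the sums are direct, the $\zeta_{n,I}$ are independent and Haar distributed, given $W$. Let $I^+$ be the union of $I$ and the deleted run following it. By binary expansion, $Z_{n,I}$ is finitarily isomorphic as a measure space to $[0,1]^{I^+}$. Make all these identifications once for each pattern of intervals up to translation. For each $n$ the sets $I^+$ partition $\Zb$, so we obtain a copy of $\Bb_\infty$. These copies are independent of each other and of $W$, and they depend finitarily and equivariantly on $W$ and $x$.

Conversely, each $z^tf_k$ lies in some $M_n(I)$, and the value of $x$ on it is recovered finitarily from $W$ and finitely many of the $\zeta$'s. Thus $W\times\widehat M\cong W\times\prod_n\Bb_\infty$, and Lemma~\ref{L-product} applies.
\end{proof}

\begin{lemma} \label{L-free}
If $M$ is a nonzero submodule of $\Qb(z)$, then $\widehat M\cong\Bb_\infty$.
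\end{lemma}
\begin{proof}
We may assume that $1\in M$. Let $v$ be the Gauss extension of the $2$-adic valuation to $\Qb(z)$; its residue field is $\Fb_2(z)$. For $n\ge1$ put $M_n=\{f\in M:v(f)\ge2-n\}$. Then $2\in M_1$ and $1\in M_2\setminus M_1$, and each $M_{n+1}/M_n$ embeds in $\Fb_2(z)$. Omit repetitions from the chain. By Corollary~\ref{C-product} and Theorem~\ref{T-field}, $\widehat M$ is finitarily isomorphic to the product of $\widehat{M_1}$ and a nonempty family of Bernoulli shifts on finite alphabets. Apply Lemma~\ref{L-marker} to $M_1$ and one of these shifts, and then Lemma~\ref{L-product}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T-main}]
By Lemma~\ref{L-chain} and Corollary~\ref{C-product}, $X$ is finitarily isomorphic to a finite or countable product of duals of basic modules. By Theorem~\ref{T-field} and Lemma~\ref{L-free}, each factor is finitarily isomorphic to some $\Bb_{h_n}$. By Lemma~\ref{L-product}, $X\cong\Bb_{h}$ with $h=\sum_nh_n$, and $h$ is the entropy of $T$ because entropy is an isomorphism invariant.
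\end{proof}

\begin{proof}[Proof of Corollaries~\ref{C-almost} and \ref{C-open}]
The trivial group is the only one of entropy $0$, and both statements are clear for it. Entropy is invariant under almost topological conjugacy. Conversely, if the entropies agree, Theorem~\ref{T-main} gives an equivariant measure-preserving homeomorphism between invariant conull sets. These sets are dense. By Lavrentiev's theorem the map extends to a homeomorphism between $G_\delta$ sets. Restrict it to the intersection of all translates of its domain. The restriction is equivariant by continuity, and its domain and range are invariant dense $G_\delta$ sets. This proves Corollary~\ref{C-almost}.

For Corollary~\ref{C-open}, pull back the time-zero partition of $\Bb_h$. Its atoms are relatively open in a conull set, so they are the traces of open subsets of $X$. These open sets are disjoint because the conull set is dense.
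\end{proof}

\end{document}
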